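\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assump}[theo]{Assumption}
\newtheorem{rmk}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Homogenization of multistable reaction-diffusion equations in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

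\begin{abstract}
We determine the large-scale dynamics of spatially periodic multistable reaction-diffusion equations, in any dimension and for initial data of arbitrary geometry. The stable periodic steady states form a finite lattice. We introduce a first-order geometric evolution for maps with values in this lattice, whose only coefficients are the extreme speeds of the propagating terraces, and we prove comparison and existence for it. Every solution of the parabolic equation is trapped at time $t$ between two such evolutions, whose data are thinned and thickened by $t^{1-\theta}$. The stable states need not be ordered, the terraces may change with the direction, and their speeds may vanish or have either sign. We deduce a homogenization theorem and a law of spreading from arbitrary sets. An example shows that the region invaded from a compact set can be non-convex.
\end{abstract}

\section{Introduction}\label{sec:intro}

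We study the equation
\begin{equation}\label{eq:rd}
\partial_t u=\dv(A(x)\nabla u)+f(x,u),\qquad t>0,\ x\in\R^N,
\end{equation}
with $N\ge1$. The matrix field $A$ is smooth, symmetric and uniformly positive definite, and $f$ is of class $C^1$. Both are periodic in $x$, which always means $\Z^N$-periodic. We suppose that $0$ and a positive periodic function $\bar p$ are steady states.

For a periodic steady state $q$, let $\lambda_q$ be the periodic principal eigenvalue of $\dv(A\nabla\,\cdot)+\partial_uf(x,q)$. We call $q$ \emph{linearly stable} if $\lambda_q<0$ and \emph{linearly unstable} if $\lambda_q>0$. The following hypothesis is in force throughout.

\begin{assump}[Multistable case]\label{ass}
The states $0$ and $\bar p$ are linearly stable, and $\lambda_q\neq0$ for every periodic steady state $0\le q\le\bar p$.
\end{assump}

This is the framework of \cite{GR25}. The second requirement is generic, see Proposition~\ref{prop:generic} in the Appendix.

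Let $\cP$ be the set of linearly stable periodic steady states between $0$ and $\bar p$, with the pointwise order. Two of its elements may cross. If they are ordered and distinct, they are strictly ordered, by the strong maximum principle. We shall see that $\cP$ is a finite lattice: any $a,b\in\cP$ have a greatest lower bound $a\wedge b$ and a least upper bound $a\vee b$ in $\cP$. We let $H$ be the largest length of a chain $\bar p=p_0>\dots>p_H=0$ in $\cP$. The bistable case is $H=1$.

\paragraph{Pulsating fronts and terraces} We only need monotone fronts between stable states, so we include these properties in the definition.

\begin{defi}\label{def:front}
Let $a>b$ in $\cP$ and $e\in\Sph$. A \emph{front} from $a$ to $b$ with direction $e$ and speed $c\in\R$ is an entire solution $w(t,x)=\Psi(x,x\cdot e-ct)$ of \eqref{eq:rd}, where $\Psi(x,z)$ is periodic in $x$, nonincreasing in $z$, and $\Psi(\cdot,-\infty)=a$, $\Psi(\cdot,+\infty)=b$.

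A \emph{terrace} from $a$ to $b$ with direction $e$ consists of states $a=q_0>\dots>q_J=b$ in $\cP$ and of fronts from $q_{j-1}$ to $q_j$ with direction $e$, whose speeds satisfy $c_1\le\dots\le c_J$.
\end{defi}

The notion comes from Fife and McLeod \cite{FM} and from Ducrot, Giletti and Matano \cite{DGM}. Our starting point is the existence theorem of Giletti and Rossi \cite[Theorem 1.5]{GR20}. We quote it in the form of \cite[Theorem 1.3]{GR25}, applied to the unknown $u-b$.

\begin{theo}[\cite{GR20}]\label{th:GR}
For all $a>b$ in $\cP$ and $e\in\Sph$ there is a terrace from $a$ to $b$ with direction $e$.
\end{theo}

We denote the speeds of its uppermost and lowermost fronts by
$$c^-(a,b,e):=c_1\ \le\ c_J=:c^+(a,b,e).$$
They do not depend on the choice of the terrace and are Lipschitz continuous in $e$ (Proposition~\ref{prop:speeds}). We extend them to positively $1$-homogeneous functions of $e\in\R^N$.

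It is also shown in \cite{GR20} that the number of fronts in the terrace can change with $e$; see \cite{DG} for further examples. The authors of \cite{GR20} ask how this affects the Cauchy problem. In \cite{GR25} they treat planar-like data when no speed vanishes. They also treat compactly supported data when the speeds are positive, provided that either all terraces have the same states, or $\cP$ is totally ordered and certain Wulff shapes are $C^1$. The general compactly supported case is stated there as an open problem.

For data of general geometry, the results we know of involve two phases only. The limit under hyperbolic scaling is then a motion with normal velocity $c(e)$. This was proved by Barles and Souganidis \cite{BS} for homogeneous bistable reactions with periodic linear terms, assuming the existence of pulsating fronts. Alfaro and Giletti \cite{AG} treated monostable reactions and convex initial sets. Lin and Zlato\v s \cite{LZ} treated ignition reactions and, more generally, two-phase equations with positive speeds. Spreading from unbounded sets is studied by Hamel and Rossi \cite{HR} in homogeneous media. Guo, Hamel and Rossi \cite{GHR} study it in periodic media, when $c$ is positive and is the support function of its Wulff shape.

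With more than two phases, interfaces collide, travel together and split again according to their orientation. Where two states cross, their interfaces can also cross each other. The resulting junctions have codimension two or more, and one could expect them to obey laws that no planar solution detects. We show that they do not: the terraces determine the large-scale dynamics.

\paragraph{The effective problem} A map $U$ with values in $\cP$ is \emph{upper semicontinuous} if $U\le U(X)$ near each point $X$, and \emph{lower semicontinuous} if $U\ge U(X)$ near each $X$. For any $U$, the envelopes $U^*(X)$ and $U_*(X)$ are the $\vee$ and the $\wedge$ of the values of $U$ in a sufficiently small ball around $X$. The symbol $\nabla$ always refers to the space variables.

\begin{defi}\label{def:eff}
An upper semicontinuous map $U:[0,\infty)\times\R^N\to\cP$ is an \emph{effective subsolution} if the following holds at every $X=(t,x)$ with $t>0$. Whenever $b<a:=U(X)$, $\phi$ is $C^1$, and $U\le b$ on $\{\phi>\phi(X)\}$ near $X$, one has
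$$\partial_t\phi(X)+c^-(a,b,\nabla\phi(X))\ge0.$$
A lower semicontinuous map $V$ is an \emph{effective supersolution} if the following holds at every such $X$. Whenever $a>b:=V(X)$, $\phi$ is $C^1$, and $V\ge a$ on $\{\phi<\phi(X)\}$ near $X$, one has
$$\partial_t\phi(X)+c^+(a,b,\nabla\phi(X))\le0.$$
\end{defi}

The first condition says that $a$ does not advance into $b$ faster than the uppermost front of the terrace. The second says that $b$ gives way to $a$ at least as fast as the lowermost one. For $H=1$ this is the viscosity formulation of motion with normal velocity $c(e)$, see \cite{BSS}. The closest earlier notion with several levels is Giga's proper viscosity solution of a first-order equation with shocks \cite{Giga}, where the unknown is real valued.

For $G:\R^N\to\cP$ and $\rho>0$, define the thickened and thinned maps
$$G^\rho(x):=\bigvee_{|y-x|<\rho}G(y),\qquad G_\rho(x):=\bigwedge_{|y-x|<\rho}G(y).$$
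Each value $G(x)$ is a function on $\R^N$, and we write $\ev{G}(x):=G(x)(x)$. Likewise $\ev{U}(t,x):=U(t,x)(x)$.

\paragraph{Main results} We first solve the effective problem.

\begin{theo}[Effective problem]\label{th:eff}
\begin{enumerate}[$(i)$]
\item Let $U$ be an effective subsolution and $V$ an effective supersolution. If, for some $\rho>0$, $U(0,x)\le V(0,y)$ whenever $|x-y|<\rho$, then $U\le V$.
\item For every $G:\R^N\to\cP$ there is a largest effective subsolution $S[G]$ with $S[G](0,\cdot)\le G^*$. Its envelope $S[G]_*$ is an effective supersolution, and $S[G]_*(0,\cdot)\ge G_*$.
\end{enumerate}
\end{theo}

The next theorem is our main result.

\begin{theo}[Large-scale dynamics]\label{th:main}
There is $\eta>0$ and, for each $0<\theta<\frac1{H+2}$, a time $T_\theta$ with the following property. Let $F,G:\R^N\to\cP$ be arbitrary, and let $u$ solve \eqref{eq:rd} with a measurable datum such that $\ev{F}-\eta\le u_0\le\ev{G}+\eta$. Then, for all $t\ge T_\theta$ and $x\in\R^N$,
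$$\ev{S[F_\rho]}(t,x)-\frac1t\ \le\ u(t,x)\ \le\ \ev{S[G^\rho]}(t,x)+\frac1t,\qquad\text{where }\rho=t^{1-\theta}.$$
\end{theo}

The constants do not depend on the data, and nothing is assumed about the terraces. Two bounds are needed in general, because a bounded seed, which is a point on the large scale, may either die out or invade. The next two theorems give situations in which the bounds close up.

The first concerns the rescaled equation
\begin{equation}\label{eq:eps}
\partial_tu^\eps=\eps\dv\big(A(x/\eps)\nabla u^\eps\big)+\eps^{-1}f(x/\eps,u^\eps),
\end{equation}
with data that need not be close to stable states. For a continuous periodic $h$ with $-\eta\le h\le\bar p+\eta$, let $v_h$ solve \eqref{eq:rd} with datum $h$. Let $\Pi(h)$ be the least $p\in\cP$ such that $\limsup_{t\to\infty}\max(v_h(t,\cdot)-p)\le0$. In particular $\Pi(h)=p$ if $v_h$ converges to $p\in\cP$.

\begin{theo}[Homogenization]\label{th:hom}
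Let $g(x,y)$ be uniformly continuous on $\R^N\times\R^N$ and periodic in $y$, with $0\le g(x,y)\le\bar p(y)$. For $|s|<\eta$, let $u^\eps_s$ solve \eqref{eq:eps} with datum $g(x,x/\eps)+s$, and put $G_s(x):=\Pi(g(x,\cdot)+s)$.

For all but countably many $s$, there is an open set of full measure in $(0,\infty)\times\R^N$ on which $S[G_s]$ is locally constant and
$$u^\eps_s(t,x)-S[G_s](t,x)(x/\eps)\longrightarrow0\quad\text{locally uniformly as }\eps\to0.$$
\end{theo}

Exceptional values of $s$ do occur: the datum may be an unstable steady state.

The second concerns invasions. We assume that
\begin{equation}\label{eq:inv}
c_*:=\min_{e\in\Sph}c^-(\bar p,0,e)>0,
\end{equation}
which by \cite{GR25} is the condition for large compactly supported data to converge locally to $\bar p$.

\begin{theo}[Spreading from arbitrary sets]\label{th:spread}
Assume \eqref{eq:inv}. There is $R_1>0$ such that the following holds for $0<\theta<\frac1{H+2}$ and $0\le u_0\le\bar p$.
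\begin{enumerate}[$(i)$]
\item Let $\Omega\ne\emptyset$ be closed and $D>0$. Suppose that $u_0(x)\le\eta$ when $\dist(x,\Omega)>D$, and that each point of $\Omega$ is within distance $D$ of the centre of a ball of radius $R_1$ on which $u_0\ge\bar p-\eta$. Then $U:=S[\bar p\ind_\Omega]$ is nondecreasing in $t$, and for large $t$ and all $x$,
\begin{equation}\label{eq:spread}
\ev{U}(t-t^{1-\theta},x)-\frac3t\le u(t,x)\le\ev{U}(t+t^{1-\theta},x)+\frac3t.
\end{equation}
\item If $u_0$ has compact support and $u(t,\cdot)\to\bar p$ locally uniformly, then \eqref{eq:spread} holds with $U(t,x)=W(x/t)$. Here $W$ is the largest upper semicontinuous, compactly supported map $\R^N\to\cP$ such that
\begin{equation}\label{eq:wulff}
\xi\cdot\nabla\psi(\xi)\le c^-\big(W(\xi),b,\nabla\psi(\xi)\big)
\end{equation}
whenever $b<W(\xi)$, $\psi$ is $C^1$, and $W\le b$ on $\{\psi>\psi(\xi)\}$ near $\xi$.
\end{enumerate}
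\end{theo}

Part $(ii)$ expresses the spreading shapes $\{W\ge p\}$ through the terrace speeds, as asked in \cite{GR25}, whether or not the stable states are ordered. For $H=1$, linear test functions show that $\{W=\bar p\}$ is contained in the Wulff shape $\bigcap_e\{\xi\cdot e\le c(e)\}$, and this convex set satisfies \eqref{eq:wulff}. We thus recover the Freidlin--G\"artner formula of \cite{Rossi}; see also \cite{W02}. No formula of that type can describe the invaded region in general.

\begin{prop}\label{prop:nonconvex}
In dimension $N=3$ there is an equation satisfying Assumption~\ref{ass} and \eqref{eq:inv} for which the invaded region $\{W\neq0\}$ is not convex.
\end{prop}

\begin{rmk}
We do not claim that the range of $\theta$ is optimal. For $H=1$ its endpoint $1/3$ is the exponent of Capuzzo-Dolcetta and Ishii \cite{CDI} for periodic Hamilton--Jacobi equations. Our results locate the interfaces and do not describe the profile of $u$ inside them.
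\end{rmk}

\paragraph{Plan of the paper} Section~\ref{sec:three} explains the mechanism in the simplest case. The proof of Theorems~\ref{th:eff} and~\ref{th:main} then has three steps:
\begin{enumerate}
\item a stability estimate that is uniform over all fronts, standing ones included (Section~\ref{sec:fronts});
\item a comparison between solutions of \eqref{eq:rd} and effective supersolutions (Section~\ref{sec:descent});
\item the construction of $S[G]$ (Section~\ref{sec:perron}).
\end{enumerate}
Theorems~\ref{th:hom} and~\ref{th:spread} are proved in Section~\ref{sec:conseq}, and Proposition~\ref{prop:nonconvex} in Section~\ref{sec:example}.

\section{The case of three stable states}\label{sec:three}

This section is informal and is not used later. Let $\cP=\{0,p,\bar p\}$. A map $U$ is then a pair of nested sets $\{U=\bar p\}\subset\{U\ge p\}$. Where their boundaries are apart, each moves with the speed of its own front. Where they coincide, with normal $e$, the terrace from $\bar p$ to $0$ decides what happens. If it has two fronts, the boundaries keep their own speeds. If it has one, they move together with the speed of that front. In the example of \cite[Proposition 1.6]{GR20} both cases occur, so a curved double interface can split along part of its length. Definition~\ref{def:eff} prescribes no separate law for the edge of the split.

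To see why none is needed, suppose that $U(X)\le V(Y)$ whenever $|X-Y|<r-\delta t$, where $X=(t,x)$ and $\delta>0$ is small. Suppose also that $a:=U(X)>b:=V(Y)$ for a pair at the critical distance. Then $V\ge a$ in a ball whose boundary contains $Y$, and $U\le b$ in an ellipsoid whose boundary contains $X$. This is so however complicated the interfaces are. The two boundaries have the same spatial normal $e$, and the second moves strictly faster because the radius shrinks. Definition~\ref{def:eff} gives $c^+(a,b,e)<c^-(a,b,e)$, which contradicts the order of the speeds in a terrace.

When $a$ and $b$ cross, one has to use the states $a\wedge b$ and $a\vee b$ as well. In the actual proof $U$ is replaced by a solution of \eqref{eq:rd}, for which the state $a$ depends on the scale at which one looks. We shall lower this state repeatedly on a decreasing sequence of scales.

\section{Uniform estimates on pulsating fronts}\label{sec:fronts}

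All solutions below take values in $[-1,\bar p+1]$, so we may assume that $|\partial_uf|\le\Lambda$ everywhere, with $\Lambda\ge1$. The letter $C$ denotes constants depending only on the equation.

We often appeal to the \emph{symmetry} $u\mapsto\bar p-u$. It turns \eqref{eq:rd} into an equation satisfying the same hypotheses and reverses the order of $\cP$. It sends a front with direction $e$ and speed $c$ to one with direction $-e$ and speed $-c$. Hence it preserves terraces and exchanges effective sub- and supersolutions. Constants are chosen to work for both equations.

\subsection{The lattice of stable states}

For $p\in\cP$, let $\varphi_p$ be the periodic principal eigenfunction obtained after replacing $\partial_uf(x,p)$ with a close smooth approximation. There are $\lambda>0$, $\gamma\in(0,\frac13)$ and $\Gamma\ge1$ such that
\begin{equation}\label{eq:phi}
\Gamma^{-1}\le\varphi_p\le1,\qquad\dv(A\nabla\varphi_p)+\partial_uf(x,s)\varphi_p\le-\lambda\varphi_p\quad\text{if }|s-p(x)|\le3\gamma.
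\end{equation}
Thus $p+\gamma\varphi_p$ and $p+\gamma e^{-\lambda t}\varphi_p$ are supersolutions, and the opposite signs give subsolutions. In particular $p$ is an isolated steady state. The periodic steady states in $[0,\bar p]$ form a compact set on which $\lambda_q$ is continuous and does not vanish. So $\cP$ is compact, hence finite. We take the same $\lambda,\gamma,\Gamma$ for all $p$, with $\|p-p'\|_\infty>2\gamma$ for distinct $p,p'\in\cP$.

\begin{lem}\label{lem:local}
The set $\cP$ is a lattice, and there is $K\ge1$ such that, for any solutions $u,v$ and any $a,b\in\cP$:
\begin{enumerate}[$(i)$]
\item if $u(0,\cdot)\le v(0,\cdot)$ in $B_R(x)$, then $u(t,x)\le v(t,x)+Ce^{(K-\lambda)t-R}$;
\item if $u(0,\cdot)\le\min(a,b)+\gamma/\Gamma$ in $B_{Kt}(x)$, then $u(t,x)\le(a\wedge b)(x)+Ce^{-\lambda t}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $K$ large, $z(t,y)=Ce^{(K-\lambda)t-R}\sum_i\cosh(\sqrt N(y_i-x_i))$ satisfies $\partial_tz\ge\dv(A\nabla z)+\Lambda z$. For $C$ large it dominates $u-v$ at $t=0$. This gives $(i)$.

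Let $v$ start from the generalized supersolution $h=\min(a+\gamma\varphi_a,b+\gamma\varphi_b)$. It decreases uniformly to a periodic steady state $q$. By \eqref{eq:phi}, $0\le q\le\min(a,b)<h$. By comparison, $q$ lies above every steady state that is below $a$ and $b$. If $q$ were linearly unstable, adding to it a small multiple of its principal eigenfunction would give a subsolution below $h$, and $v$ could not converge to $q$. Hence $q\in\cP$ and $q=a\wedge b$. The existence of $a\vee b$ follows by symmetry. After a finite time $v\le q+\gamma\varphi_q$, so $v\le q+Ce^{-\lambda t}$. Now $(ii)$ follows from $(i)$ with $R=Kt$.
\end{proof}

\subsection{Fronts are steep away from the stable states}

Given a front $w$ with direction $e$, choose $k$ among the coordinate vectors and their opposites so that $k\cdot e\ge1/\sqrt N$. Set
$$d(t,x):=w(t,x-k)-w(t,x)\ge0.$$
This difference will replace $\partial_tw$, which vanishes for a standing front. By monotonicity and periodicity, for any periodic function $h$ and $j\in\Z$,
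\begin{equation}\label{eq:cell}
\begin{aligned}
w(0,\cdot+jk)\ge h\text{ on }[0,1]^N&\ \Longrightarrow\ \Psi(\cdot,z)\ge h\text{ for }z\le jk\cdot e-\sqrt N,\\
w(0,\cdot+jk)\le h\text{ on }[0,1]^N&\ \Longrightarrow\ \Psi(\cdot,z)\le h\text{ for }z\ge jk\cdot e+\sqrt N.
\end{aligned}
\end{equation}
The functions $w(0,\cdot+jk)$ are equicontinuous, so the limits $\Psi(\cdot,\pm\infty)$ are uniform. Lemma~\ref{lem:local}$(ii)$ then gives $w(t,x)\le b(x)+Ce^{-\lambda t}$ for $x\cdot e\ge z_0+Kt$, with some $z_0$. This forces $c\le K$. By symmetry, every front satisfies
\begin{equation}\label{eq:cK}
|c|\le K.
\end{equation}

\begin{lem}\label{lem:steep}
For each $\sigma>0$ there is $\kappa(\sigma)>0$ with the following property. If $w$ is any front and $d(X)<\kappa(\sigma)$, then $|w-p|\le\sigma$ in the space-time ball $B_{\sqrt N+2}(X)$ for some $p\in\cP$.
\end{lem}

\begin{proof}
Suppose that the conclusion fails for fronts $w_n$ and points $X_n$ with $d_n(X_n)\to0$. After translations and an extraction, we may assume that $a,b,k$ do not depend on $n$, that $X_n\in\{0\}\times[0,1]^N$ converges, and that $w_n$ converges locally uniformly to an entire solution $q$. The ordered solutions $q(t,x-k)\ge q(t,x)$ touch at time $0$. They coincide, by the strong maximum principle and forward uniqueness. Given $\tau\in\R$ and $h\in\Z^N$, \eqref{eq:cK} yields
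$$w_n(t,x+jk)\le w_n(t+\tau,x+h)\le w_n(t,x-jk)\qquad\text{for }j\ge\sqrt N(|h|+K|\tau|).$$
So $q$ is a periodic steady state. It is not in $\cP$, by the choice of $w_n$. Hence $\lambda_q>0$ and $b<q<a$. It remains to show that fronts cannot converge to such a state. By symmetry we may assume that their speeds are nonnegative, so that $w_n$ is nondecreasing in $t$.

Since $A$ is symmetric, the Dirichlet principal eigenvalue of the linearization at $q$ in a large ball $B_R$ is a positive number $2\mu$ \cite[Lemma 3.6]{BHR}. Let $\psi$ be the eigenfunction, with $\psi(0)=1$. Fix $\omega\in(0,q(0)-b(0))$ so small that $q-\eps e^{\mu t}\psi$ is a supersolution in $B_R$ as long as $0<\eps e^{\mu t}\le2\omega$. Let $v\le q$ be a solution with $v(0,\cdot)\not\equiv q$. Then $v(1,\cdot)\le q-\eps\psi$ in $B_R$ for small $\eps$, and therefore
\begin{equation}\label{eq:hair}
v(t,0)\le q(0)-2\omega\quad\text{for some }t>0.
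\end{equation}

For large $n$, let $j_n\ge0$ be the largest integer with $w_n(0,j_nk)\ge q(0)-\omega$. Let $v$ be a limit of $w_n(\cdot,\cdot+j_nk)$. Then $v\le q$ because $j_n\ge0$, and $v(0,k)\le q(k)-\omega$ because $j_n$ is maximal. By monotonicity in time, $v(t,0)\ge q(0)-\omega$ for all $t\ge0$. This contradicts \eqref{eq:hair}.
\end{proof}

\subsection{Stability up to a logarithmic shift}

Fife and McLeod \cite{FM} absorb a perturbation by shifting the front continuously. A standing front may admit no continuous family of shifts, and it may be unstable. We interpolate between its lattice translates instead.

\begin{prop}\label{prop:stab}
There is $\eps_0\in(0,\gamma/\Gamma]$ such that, for every front $w(t,x)=\Psi(x,x\cdot e-ct)$ and every solution with $u(0,\cdot)\le w(0,\cdot)+\eps_0$,
$$u(t,x)\le\Psi\big(x,x\cdot e-ct-C\ln(2+t)\big)+Ce^{-\lambda t/2}\qquad\text{for }t\ge0,\ x\in\R^N.$$
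\end{prop}

\begin{proof}
Let $\kappa=\min(\kappa(\gamma),\gamma)$. For $p\in\cP$, let $E_p$ be the set of $X$ such that $d(X)<\kappa$ and $|w-p|\le\gamma$ in $B_{\sqrt N+2}(X)$. These sets cover $\{d<\kappa\}$. They are at mutual distance at least $2$, since otherwise two elements of $\cP$ would differ by at most $2\gamma$ on a whole cell. By mollification we find smooth functions $0\le\chi_p\le1$ with disjoint supports, equal to $1$ near $E_p$, whose derivatives are bounded independently of $w$. Put $\Phi=1+\sum_p\chi_p(\varphi_p-1)$, so that $\Gamma^{-1}\le\Phi\le1$.

For $0<\eps\le\gamma/\Gamma$ consider
$$\bar w=w+s(t)\,d+\beta(t)\,\Phi,\qquad s(t)=C_1\eps e^{3\Lambda t},\quad\beta(t)=\Gamma\eps e^{-\lambda t},$$
up to the time $\tau(\eps)=\frac1{3\Lambda}\ln\frac1{C_1\eps}$ at which $s=1$. Both $w$ and $w+d$ are solutions. Hence, for some $\xi$ between $w+sd$ and $\bar w$,
\begin{align*}
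\partial_t\bar w-\dv(A\nabla\bar w)-f(x,\bar w)
&=3\Lambda sd+s\big[f(x,w+d)-f(x,w)\big]-\big[f(x,w+sd)-f(x,w)\big]\\
&\quad+\beta\big\{\partial_t\Phi-\lambda\Phi-\dv(A\nabla\Phi)-\partial_uf(x,\xi)\Phi\big\}.
\end{align*}
The first line on the right is at least $\Lambda sd\ge0$. On $E_p$ we have $|\xi-p|\le3\gamma$, so the braces are nonnegative by \eqref{eq:phi}. Elsewhere $\Lambda sd\ge\Lambda C_1\eps\kappa$, while the second line is at least $-C\eps$. So $\bar w$ is a supersolution for a suitable $C_1$, independent of $w$ and $\eps$. Consequently
\begin{equation}\label{eq:step}
u(0,\cdot)\le w(0,\cdot)+\eps\ \Longrightarrow\ u(t,x)\le w(t,x-k)+\Gamma\eps e^{-\lambda t}\quad\text{for }0\le t\le\tau(\eps).
\end{equation}

Choose $\eps_0$ so that $\tau(\eps_0)\ge1$ and $\Gamma e^{-\lambda\tau(\eps_0)/2}\le1$. Define $t_0=0$, $t_{j+1}=t_j+\tau(\eps_j)$ and $\eps_j=\eps_0e^{-\lambda t_j/2}$. Applying \eqref{eq:step} to the translates of $w$, we get by induction $u(t_j,x)\le w(t_j,x-jk)+\eps_j$, and
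$$u(t,x)\le w(t,x-(j+1)k)+\Gamma\eps_0e^{-\lambda t/2}\qquad\text{for }t_j\le t\le t_{j+1}.$$
Finally $\tau(\eps_{j+1})=(1+\frac\lambda{6\Lambda})\tau(\eps_j)$. So $t_j$ grows geometrically, and $j+1\le C\ln(2+t_j)$.
\end{proof}

\subsection{Comparing the speeds}

\begin{lem}\label{lem:two}
Let $w$ be a front from $a$ to $b$ with direction $e$ and speed $c$, and $w'$ a front from $a'$ to $b'$ with direction $e'$ and speed $c'$. If
\begin{equation}\label{eq:overlap}
a\le a',\qquad b\le b',\qquad a\not\le b',
\end{equation}
then $c\le c'+4K|e-e'|$.
\end{lem}

\begin{proof}
Choose $z_0$ with $\Psi(\cdot,z_0)\le b+\eps_0$ and $\Psi'(\cdot,-z_0)\ge a'-\eps_0$. For large $t$, pick $\zeta\in\Z^N\cdot e'$ with $0\le\zeta-2z_0-3Kt|e-e'|\le1$. Considering the cases $x\cdot e\ge z_0$ and $x\cdot e<z_0$, we find
$$w(0,x)\le\Psi'(x,x\cdot e'-\zeta)+\eps_0\qquad\text{for }|x|\le3Kt.$$
Take $x_0$ with $a(x_0)>b'(x_0)$, and $x_t\in x_0+\Z^N$ within distance $\sqrt N$ of $(ct-\sqrt t)e$. Then $B_{Kt}(x_t)\subset B_{3Kt}$ and $w(t,x_t)\to a(x_0)$. Lemma~\ref{lem:local}$(i)$ and Proposition~\ref{prop:stab}, applied to a translate of $w'$, give
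$$w(t,x_t)\le\Psi'\Big(x_0,\big(c\,e\cdot e'-c'-3K|e-e'|\big)t+o(t)\Big)+o(1).$$
The coefficient of $t$ therefore cannot be positive. Since $|c-c\,e\cdot e'|\le K|e-e'|$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:speeds}
The speeds $c^\pm(a,b,e)$ do not depend on the choice of the terrace. They are bounded by $K$ and $4K$-Lipschitz on $\Sph$. Moreover:
\begin{enumerate}[$(i)$]
\item $c^-(a,b,e)\le c^-(a,b',e)$ if $b\le b'<a$;
\item $c^-(a,b,e)\le c^+(a',b',e)$ if $a>b$, $a'>b'$ and \eqref{eq:overlap} holds.
\end{enumerate}
\end{prop}

\begin{proof}
Assume \eqref{eq:overlap}. Take any terrace $(q_j,c_j)$ from $a$ to $b$ with direction $e$, and any terrace $(q'_i,c'_i)$ from $a'$ to $b'$ with direction $e'$. Let $i\ge1$ be the first index with $a\not\le q'_i$, and $j\ge1$ the first index with $q_j\le q'_i$. Then $q_{j-1}\le a\le q'_{i-1}$ and $q_{j-1}\not\le q'_i$. Lemma~\ref{lem:two} gives
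$$c_1\le c_j\le c'_i+4K|e-e'|.$$
If $a=a'$ then $i=1$. This shows that $c^-$ is well defined and Lipschitz, and proves $(i)$. The assertions on $c^+$ follow by symmetry, and the displayed inequality gives $(ii)$.
\end{proof}

For two phases, continuity of the speed in the direction was proved in \cite{DLL}, and Lipschitz continuity of positive front speeds in \cite{LZ}.

\section{From half-spaces to arbitrary data}\label{sec:descent}

From now on we fix $\eta:=\eps_0/2$. We also fix $t_*\ge1$ such that $Ce^{-\lambda t_*}\le\eta/2$, with $C$ as in Lemma~\ref{lem:local}.

\subsection{Lowering the state ahead of a front}

The widths of the fronts need not be bounded uniformly in $e$, since a front may be about to split in two. The next lemma avoids this difficulty by asking only for a drop to \emph{some} lower state.

\begin{lem}\label{lem:half}
There is $C_0$ with the following property. Let $a,b\in\cP$ with $a\not\le b$, let $e\in\Sph$ and $\zeta\in\R$, and put $c=c^-(a\vee b,b,e)$. Then there is $a'\in\cP$, $a'<a$, such that $u(t,x)\le a'(x)+\eta$ whenever $u$ is a solution, $t\ge C_0$, $x\cdot e\ge\zeta+ct+C_0\ln t$, and
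$$u(0,\cdot)\le a+\eta\ \text{ in }B_{Kt}(x),\qquad u(0,\cdot)\le b+\eta\ \text{ in }B_{Kt}(x)\cap\{y\cdot e\ge\zeta\}.$$
\end{lem}

\begin{proof}
Let $w$ be the uppermost front of a terrace from $a\vee b$ to $b$ with direction $e$. It has speed $c$. Its lower state $q_1$ satisfies $b\le q_1<a\vee b$, whence $a\not\le q_1$.

Call $j\in\Z$ good if $d(0,jk)<\kappa(\eta/2)$. The telescoping sum $\sum_jd(0,jk)$ is at most $\max\bar p$, so all but $C$ integers are good. For good $j$ there is a unique $p_j\in\cP$ with $|w(0,\cdot+jk)-p_j|\le\eta/2$ on $[0,1]^N$. It equals $a\vee b$ for $-j$ large and $q_1$ for $j$ large. Hence there are good integers $j<j'\le j+C$ with $a\le p_j$ and $a\not\le q:=p_{j'}$. By \eqref{eq:cell}, after a lattice translation of $w$,
$$\Psi(\cdot,z)\ge a-\eta/2\ \text{ for }z\le\zeta,\qquad\Psi(\cdot,z)\le q+\eta/2\ \text{ for }z\ge\zeta+C.$$
We set $a'=a\wedge q<a$.

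Let $v$ be the solution whose datum is $a+\eta$ on $\{y\cdot e<\zeta\}$ and $\min(a,b)+\eta$ elsewhere. Since $w\ge b$, this datum is below $w(0,\cdot)+\eps_0$. By Proposition~\ref{prop:stab} and Lemma~\ref{lem:local}$(ii)$,
$$v(s,y)\le\min(a,q)(y)+\eta\qquad\text{for }s\ge C,\quad y\cdot e\ge\zeta+cs+C\ln s.$$
If $C_0$ is large, this applies at $s=t-t_*$ on all of $B_{Kt_*}(x)$. Lemma~\ref{lem:local}$(ii)$ then gives $v(t,x)\le a'(x)+\eta/2$. Finally $u(t,x)\le v(t,x)+\eta/2$ by Lemma~\ref{lem:local}$(i)$.
\end{proof}

\subsection{Descending through the lattice}

The next proposition is the core of the paper. Convolution with a shrinking ball is a device from free boundary problems, see e.g.\ \cite{Kim}. A contact argument between a solution and a moving set is used for two phases in \cite{Rossi}.

\begin{prop}\label{prop:core}
Let $0<\theta<\frac1{H+2}$. There is $T_\theta$ such that the following holds for all $T\ge T_\theta$, all $G:\R^N\to\cP$, and all solutions with $-\eta\le u_0\le\bar p+\eta$.
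\begin{enumerate}[$(i)$]
\item Suppose that $u_0\le\ev{G}+\eta$ and that $V$ is an effective supersolution with $G(x)\le V(0,y)$ for $|x-y|<T^{1-\theta}$. Then $u(T,\cdot)\le\ev{V}(T,\cdot)+1/T$.
\item Suppose that $u_0\ge\ev{G}-\eta$ and that $U$ is an effective subsolution with $G(x)\ge U(0,y)$ for $|x-y|<T^{1-\theta}$. Then $u(T,\cdot)\ge\ev{U}(T,\cdot)-1/T$.
\end{enumerate}
\end{prop}

We first record that the effective problem has finite speed of propagation.

\begin{lem}\label{lem:cone}
If $V$ is an effective supersolution and $V(0,\cdot)\ge p$ in $B_R(x_0)$, then $V(t,x)\ge p$ for $|x-x_0|+Kt<R$. The symmetric statement holds for subsolutions.
\end{lem}

\begin{proof}
Let $\phi=\sqrt{|x-x_0|^2+\eps^2}+(K+\eps)t-R$. Suppose that the compact set $\{V\not\ge p\}\cap\{\phi\le0\}$ is nonempty, and let $Y$ minimize $\phi$ on it. The time of $Y$ is positive. With $b=V(Y)$, lower semicontinuity gives $V\ge p\vee b>b$ on $\{\phi<\phi(Y)\}$ near $Y$. Hence $K+\eps+c^+(p\vee b,b,\nabla\phi(Y))\le0$. This is impossible, because $|\nabla\phi|\le1$. Now let $\eps\to0$.
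\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
By symmetry it suffices to prove $(i)$. Set
$$r=\frac{T^{1-\theta}}{7K},\qquad\delta=\frac r{2T},\qquad\ell_j=\frac{\delta r}{20K^2}\Big(\frac\delta{8K}\Big)^j\quad(0\le j\le H).$$
The smallest scale $\ell_H$ is a constant multiple of $T^{1-(H+2)\theta}$. We take $T$ so large that $r\ge t_*$, $\ell_H\ge1+C_0+C_0\ln T$ and $Ce^{-\lambda\ell_H}\le1/T\le\eta$, with $C$ as in Lemma~\ref{lem:local}. For $X=(t,x)$ with $0\le t\le T$, define
$$m(X):=\bigwedge\big\{V(Y):\ Y\in[0,\infty)\times\R^N,\ |Y-X|\le r-\delta t\big\}.$$
The radius $r-\delta t$ lies in $[r/2,r]$. We claim that
\begin{equation}\label{eq:claim}
u(t,x)\le\ev{m}(t,x)+\eta\qquad\text{for }t_*\le t\le T,\ x\in\R^N.
\end{equation}

\smallskip
\emph{Step 1: times $t_*\le t\le2r$.} Let $p$ be the $\vee$ of the values of $G$ in $B_{Kt}(x)$. Lemma~\ref{lem:local}$(ii)$ gives $u(t,x)\le p(x)+\eta$. By hypothesis $V(0,\cdot)\ge p$ in $B_{5Kr}(x)$. Lemma~\ref{lem:cone} then gives $m(t,x)\ge p$, and \eqref{eq:claim} follows.

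\smallskip
Now fix $X=(t,x)$ with $2r<t\le T$, and assume \eqref{eq:claim} at all times in $[t_*,t-1]$. We shall prove the stronger bound
\begin{equation}\label{eq:goal}
u(X)\le\ev{m}(X)+1/T.
\end{equation}
By induction on unit time intervals, this gives \eqref{eq:claim}. At $t=T$ it also gives the proposition, because $m\le V$.

We construct states $a_0>a_1>\cdots$ such that
\begin{equation}\label{eq:Aj}
u(t-\ell_j,\cdot)\le a_j+\eta\qquad\text{in }B_{2K\ell_j}(x),
\end{equation}
and we stop as soon as $a_j\le m(X)$. At that stage \eqref{eq:goal} follows from Lemma~\ref{lem:local}$(ii)$. If we have not stopped at $j$, then $a_0>\dots>a_j>0$, so $j<H$ and the scale $\ell_{j+1}$ is available.

\smallskip
\emph{Step 2: the state $a_0$.} Let $a_0$ be the $\wedge$ of the values of $V$ in $\overline B_{r/4}(X)$. If $X'=(t-\ell_0,x')$ with $|x'-x|\le2K\ell_0$, then $|X'-X|\le3K\ell_0\le r/4$. So $m(X')\le a_0$, and \eqref{eq:claim} gives \eqref{eq:Aj} for $j=0$.

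\smallskip
\emph{Step 3: from $a_j$ to $a_{j+1}$.} Assume that \eqref{eq:Aj} holds with $a_j\le a_0$ and $a_j\not\le m(X)$. Write $a=a_j$, $\ell=\ell_j$, $\ell'=\ell_{j+1}$. Let $Y$ be a point of the closed set $\{V\not\ge a\}$ nearest to $X$, and put $R=|Y-X|$ and $b=V(Y)$. Then $a\not\le b$ and
$$r/4<R\le r-\delta t.$$
In particular the time of $Y$ is positive. Write $Y-X=R(\nu_0,\nu e)$ with $\nu\in[0,1]$ and $e\in\Sph$, and let $c=c^-(a\vee b,b,e)$. Near $Y$ we have $V\ge a\vee b$ inside $B_R(X)$. Definition~\ref{def:eff} with $\phi=|\cdot-X|$, followed by the order of the speeds in the terrace, gives
\begin{equation}\label{eq:nu}
\nu_0\le-\nu\,c^+(a\vee b,b,e)\le-\nu c.
\end{equation}

Let $X'=(t-\ell,x+\xi)$ with $|\xi|\le2K\ell$ and $\xi\cdot e\ge-c\ell-\delta\ell/2$. Using $\sqrt{R^2+z}\le R+z/(2R)$, then \eqref{eq:nu} and $\ell\le\ell_0$, we find
\begin{align*}
|Y-X'|&\le R+\nu_0\ell-\nu\,\xi\cdot e+\frac{5K^2\ell^2}{2R}
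\le R-\nu(c\ell+\xi\cdot e)+\frac{10K^2\ell^2}{r}\\
&\le R+\delta\ell\le r-\delta(t-\ell).
\end{align*}
Thus $m(X')\le b$. With $\zeta=x\cdot e-c\ell-\delta\ell/2$, \eqref{eq:claim} yields
$$u(t-\ell,\cdot)\le b+\eta\qquad\text{in }B_{2K\ell}(x)\cap\{y\cdot e\ge\zeta\}.$$

We apply Lemma~\ref{lem:half} between the times $t-\ell$ and $t-\ell'$. The duration $\ell-\ell'$ lies in $[C_0,T]$. If $x'\in B_{2K\ell'}(x)$, then $B_{K(\ell-\ell')}(x')\subset B_{2K\ell}(x)$. Moreover, since $\delta\ell/2=4K\ell'$,
$$x'\cdot e-\zeta-c(\ell-\ell')=(x'-x)\cdot e+c\ell'+\delta\ell/2\ge K\ell'\ge C_0\ln T.$$
The lemma provides a state $a_{j+1}<a_j$, independent of $x'$, for which \eqref{eq:Aj} holds at rank $j+1$. This completes the construction and the proof.
\end{proof}

\section{Solving the effective problem}\label{sec:perron}

We adapt Perron's method \cite{Ishii}. Definition~\ref{def:eff} is local, so it makes sense on open subsets of $(0,\infty)\times\R^N$. It is invariant under translations and under dilations of $(t,x)$.

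\begin{lem}\label{lem:barrier}
Let $q>b$ in $\cP$. Let $\psi$ be continuous on an open set and $C^1$ near $\{\psi=0\}$. Suppose that $(\partial_t\psi,\nabla\psi)\ne0$ and $\partial_t\psi+c^-(q,b,\nabla\psi)\ge0$ on $\{\psi=0\}$. Then the map $Z$ equal to $q$ on $\{\psi\le0\}$ and to $b$ elsewhere is an effective subsolution.
\end{lem}

\begin{proof}
Suppose that $Z\le b'<Z(X)$ on $\{\phi>\phi(X)\}$ near $X$. We may assume that the space-time gradient of $\phi$ at $X$ is nonzero. Then $Z$ is not constant near $X$, so $\psi(X)=0$, $Z(X)=q$ and $b\le b'$. Also $\phi\le\phi(X)$ on $\{\psi\le0\}$ near $X$. Hence the gradient of $\phi$ at $X$ is a positive multiple of that of $\psi$. Proposition~\ref{prop:speeds}$(i)$ concludes.
\end{proof}

The $\vee$ of several subsolutions can take values that none of them takes, so the next lemma needs an argument.

\begin{lem}\label{lem:join}
If $\mathcal U$ is a nonempty family of effective subsolutions, then $Z=(\bigvee_{U\in\mathcal U}U)^*$ is an effective subsolution.
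\end{lem}

\begin{proof}
Let $Z(X)=a>b$ and $\phi(X)=0$. Let $B$ be a small closed ball centred at $X$ in which $Z\le a$, and in which $Z\le b$ on $\{\phi>0\}$. Write $\nabla\phi(X)=|\nabla\phi(X)|e$, and let $q=q_1$ in a terrace from $a$ to $b$ with direction $e$. A single front is a terrace, so
$$c^-(a,b,\nabla\phi(X))=c^+(a,q,\nabla\phi(X)).$$

Since $a\not\le q$, there are $U_n\in\mathcal U$ and $X_n\to X$ with $U_n(X_n)\not\le q$. The compact set $B\cap\{U_n\not\le q\}$ is contained in $\{\phi\le0\}$. Let $Y_n$ maximize $\tilde\phi=\phi-|\cdot-X|^2$ on it. Then $-|Y_n-X|^2\ge\tilde\phi(X_n)\to0$, so $Y_n\to X$. Put $a_n=U_n(Y_n)\le a$. Near $Y_n$ we have $U_n\le a_n\wedge q<a_n$ on $\{\tilde\phi>\tilde\phi(Y_n)\}$. By Proposition~\ref{prop:speeds}$(ii)$, at $Y_n$,
$$0\le\partial_t\tilde\phi+c^-(a_n,a_n\wedge q,\nabla\tilde\phi)\le\partial_t\tilde\phi+c^+(a,q,\nabla\tilde\phi).$$
We conclude by letting $n\to\infty$ and using the continuity of $c^+$.
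\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eff}]
$(i)$ Fix $t>0$ and $x_0,y\in\R^N$. Let $U_n(s,x)=U(s/n,x_0+(x-y)/n)$, and define $V_n$ likewise. Let $G$ be the thickening of $U_n(0,\cdot)$ by $n\rho/2$, which is a Borel map, and let $u$ start from $\ev{G}$. For large $n$, both parts of Proposition~\ref{prop:core} apply with $T=nt$. At the point $(nt,y)$ they give
$$U(t,x_0)(y)\le V(t,x_0)(y)+\frac2{nt}.$$
Let $n\to\infty$. As $y$ is arbitrary, $U(t,x_0)\le V(t,x_0)$.

\smallskip
$(ii)$ Let $\mathcal U$ be the family of effective subsolutions with initial value below $G^*$. It contains $0$. By Lemma~\ref{lem:join}, $U=(\bigvee\mathcal U)^*$ is an effective subsolution. By Lemma~\ref{lem:cone}, all members of $\mathcal U$ are below $G^*(x_0)$ in a common neighbourhood of $(0,x_0)$. So $U\in\mathcal U$, and we set $S[G]=U$ and $V=U_*$.

Suppose that $p=G_*(x_0)\neq0$, so that $G\ge p$ in some ball $B_R(x_0)$. Apply Lemma~\ref{lem:barrier} to the states $p>0$ and to $\psi=\sqrt{|x-x_0|^2+R^2/4}+Kt-R$. This gives a member of $\mathcal U$ equal to $p$ near $(0,x_0)$. Hence $V(0,\cdot)\ge G_*$.

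Suppose that $V$ is not a supersolution. Then there are a point $Y$, a state $a>b=V(Y)$ and a function $\phi$ with $\phi(Y)=0$, such that $V\ge a$ on $\{\phi<0\}$ near $Y$ and $\partial_t\phi+c^+(a,b,\nabla\phi)>0$ at $Y$. Write $\nabla\phi(Y)=|\nabla\phi(Y)|e$, and let $q=q_{J-1}$ in a terrace from $a$ to $b$ with direction $e$. Then $b<q\le a$ and $\partial_t\phi+c^-(q,b,\nabla\phi)>0$ at $Y$.

For small $r$, the function $\psi=\phi+|\cdot-Y|^2-r^2$ satisfies the same strict inequality in $B_{2r}(Y)$. Let $Z$ be the subsolution given there by Lemma~\ref{lem:barrier}. On $B_{2r}(Y)\setminus\overline B_r(Y)$ we have $Z\le U$, because $U\ge b$ and $\psi\le0$ implies $\phi<0$. So the map equal to $U\vee Z$ in $B_{2r}(Y)$ and to $U$ elsewhere belongs to $\mathcal U$. By maximality, $U\ge Z=q$ near $Y$. This contradicts $V(Y)=b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $|x-y|<\rho$ we have $(F_\rho)^*(y)\le F(x)$ and $G(x)\le(G^\rho)_*(y)$. Apply Proposition~\ref{prop:core} with $T=t$, $U=S[F_\rho]$ and $V=S[G^\rho]_*\le S[G^\rho]$.
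\end{proof}

\section{Homogenization and spreading}\label{sec:conseq}

\subsection{The initial layer and the limit $\eps\to0$}

The map $\Pi$ is well defined, because the set of admissible $p$ contains $\bar p$ and is closed under $\wedge$, by Lemma~\ref{lem:local}$(ii)$. It is nondecreasing. The next lemma is a form of Hirsch's limit set dichotomy \cite{Hirsch}; we give a direct proof.

\begin{lem}\label{lem:gen}
If $-\eta\le h<h'\le\bar p+\eta$ are continuous and periodic, then
$$\liminf_{t\to\infty}\min\big(v_{h'}(t,\cdot)-\Pi(h)\big)\ge0.$$
\end{lem}

\begin{proof}
It suffices to find $p\in\cP$ lying asymptotically above $v_h$ and below $v_{h'}$. The periodic problem is a gradient flow, so all limit points of these solutions are steady states in $[0,\bar p]$. If one of them is in $\cP$, the corresponding solution converges to it, and we take it as $p$. So assume that they are all linearly unstable.

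Suppose that $v_h(t_n,\cdot)\to q$ and $v_{h'}(t_n,\cdot)\to q'>q$ along some $t_n\to\infty$. Add to $q$ a small multiple of its principal eigenfunction. The solution with this datum increases to a steady state $p\le q'$, which attracts from below and so is not linearly unstable. Thus $p\in\cP$ and $q<p<q'$. Then $v_h<p<v_{h'}$ at some time $t_n$, hence at all later times.

Otherwise $z=v_{h'}-v_h>0$ tends to $0$ uniformly. The unstable states form a compact set. On it $\lambda_q\ge3\mu>0$, and the principal eigenfunctions satisfy $\max\varphi\le C\min\varphi$ by Harnack's inequality. Fix $\tau$ with $e^{2\mu\tau}\ge2C$. For each large $t$ there is an unstable $q$ such that both solutions stay close to $q$ on $[t,t+\tau]$, and there $\partial_tz\ge\dv(A\nabla z)+(\partial_uf(x,q)-\mu)z$. It follows that $\min z(t+\tau,\cdot)\ge2\min z(t,\cdot)$ for all large $t$, which is absurd.
\end{proof}

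\begin{proof}[Proof of Theorem~\ref{th:hom}]
Write $U_s=S[G_s]$. If $s'<s''$, uniform continuity gives $G_{s'}(x)\le G_{s''}(y)$ for $|x-y|$ small. By Theorem~\ref{th:eff},
\begin{equation}\label{eq:strict}
U_{s'}\le(U_{s''})_*\qquad\text{for }s'<s''.
\end{equation}

Fix $s$ and a small $\sigma>0$, and put $s^\pm=s\pm5\sigma$. By uniform continuity and the Arzel\`a--Ascoli theorem, there are $\rho>0$ and finitely many functions $h_i=g(x_i,\cdot)+s$ with the following property. For each $x$ there is an $i$ such that $|g(x',\cdot)+s-h_i|\le2\sigma$ for all $x'\in B_\rho(x)$. For this $i$,
$$(G_{s^-})^\rho(x)\le\Pi(h_i-3\sigma),\qquad\Pi(h_i+2\sigma)\le(G_{s^+})_\rho(x).$$
By Lemma~\ref{lem:gen} and the definition of $\Pi$, there is $t_1$ such that, for all $i$,
$$v_{h_i-2\sigma}(t_1,\cdot)\ge\Pi(h_i-3\sigma)-\eta/2,\qquad v_{h_i+2\sigma}(t_1,\cdot)\le\Pi(h_i+2\sigma)+\eta/2.$$
The function $u^\eps_s(\eps t,\eps x)$ solves \eqref{eq:rd}. Lemma~\ref{lem:local}$(i)$ with $R=\rho/\eps$ shows that, for small $\eps$ and all $x$,
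$$(G_{s^-})^\rho(x)(x/\eps)-\eta\le u^\eps_s(\eps t_1,x)\le(G_{s^+})_\rho(x)(x/\eps)+\eta.$$
Let $t$ range over a compact subset of $(0,\infty)$. For small $\eps$ we can apply Proposition~\ref{prop:core}, with $T=t/\eps$, to the dilations of $U_{s^-}$ and $(U_{s^+})_*$. We obtain
\begin{equation}\label{eq:squeeze}
U_{s^-}(t,x)(x/\eps)-\frac\eps t\le u^\eps_s(t+\eps t_1,x)\le U_{s^+}(t,x)(x/\eps)+\frac\eps t.
\end{equation}

For each $p\in\cP$, the function $s\mapsto\int_{\{U_s\ge p\}}e^{-t-|x|}\,dt\,dx$ is nondecreasing. Let $s$ be a continuity point of all these functions; this excludes countably many values. Then for almost every $X$ there is $\sigma'>0$ with $U_{s-\sigma'}(X)=U_{s+\sigma'}(X)=:p$. Near such an $X$ we have $U_{s+\sigma'}\le p$ by semicontinuity, and $U_{s-\sigma'/2}\ge p$ by \eqref{eq:strict}. So $U_{s^-}=U_s=U_{s^+}=p$ in an open neighbourhood of $X$, for $\sigma=\sigma'/10$. By \eqref{eq:squeeze}, $u^\eps_s(t,x)-p(x/\eps)\to0$ locally uniformly there. The union of these neighbourhoods is the required open set.
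\end{proof}

\subsection{Invading solutions}

\begin{proof}[Proof of Theorem~\ref{th:spread}]
By \eqref{eq:inv} and Lemma~\ref{lem:barrier}, the map
\begin{equation}\label{eq:ball}
\bar p\,\ind_{\{|x-x_0|\le R+c_*t\}}
\end{equation}
is an effective subsolution for all $x_0$ and $R\ge0$. Put $\theta_0=\frac1{H+3}$. Fix $t_1\ge\max(T_{\theta_0},1/\eta)$ with $t_1^{1-\theta_0}\le c_*t_1/2$, and let $R_1=c_*t_1$. Suppose that $u(0,\cdot)\ge\bar p-\eta$ in $B_R(x_0)$, with $R\ge R_1$. Apply Proposition~\ref{prop:core}$(ii)$ to \eqref{eq:ball} with initial radius $R-c_*t_1/2$, and iterate. We get
\begin{equation}\label{eq:grow}
u(nt_1,\cdot)\ge\bar p-\eta\quad\text{in }B_{R+c_*nt_1/2}(x_0),\qquad n=1,2,\dots
\end{equation}

$(i)$ The map $U$ lies above \eqref{eq:ball} for $R=0$ and $x_0\in\Omega$. Hence, for $\tau>0$, the supersolution $V=U_*(\cdot+\tau,\cdot)$ satisfies $V(0,y)=\bar p$ when $\dist(y,\Omega)<c_*\tau$. Theorem~\ref{th:eff}$(i)$ gives $U\le V\le U(\cdot+\tau,\cdot)$, so $U$ is nondecreasing in time.

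Take $\theta<\theta'<\frac1{H+2}$, $t$ large and $\tau=t^{1-\theta}$. Since $D+t^{1-\theta'}<c_*\tau$, Proposition~\ref{prop:core}$(i)$ with exponent $\theta'$ gives $u(t,\cdot)\le\ev{U}(t+\tau,\cdot)+1/t$. Next let $\tau'\in(\tau-t_1,\tau]$ be a multiple of $t_1$. By \eqref{eq:grow}, $u(\tau',\cdot)\ge\bar p-\eta$ within distance $c_*\tau'/2-D\ge t^{1-\theta'}$ of $\Omega$. Proposition~\ref{prop:core}$(ii)$, applied between the times $\tau'$ and $t$, gives
$$u(t,\cdot)\ge\ev{U}(t-\tau',\cdot)-\frac1{t-\tau'}\ge\ev{U}(t-\tau,\cdot)-\frac2t.$$

$(ii)$ At some time $t_2$ we have $u\ge\bar p-\eta$ in $B_{R_1}$. At that time $u\le\eta$ outside a bounded set, by Lemma~\ref{lem:local}$(i)$. So the bounds just proved apply to $u(t_2+\cdot,\cdot)$ with $\Omega=\{0\}$. Using them with a slightly larger exponent absorbs the shift $t_2$ and gives \eqref{eq:spread}.

The datum $\bar p\ind_{\{0\}}$ is invariant under dilations, hence so is $U$. Thus $U(t,x)=W(x/t)$, and $W$ vanishes outside $\overline B_K$ by Lemma~\ref{lem:cone}. Let $W'$ be any upper semicontinuous, compactly supported map. Put $U'(t,x)=W'(x/t)$ for $t>0$ and $U'(0,\cdot)=\bar p\ind_{\{0\}}$. It remains to check that $U'$ is an effective subsolution if and only if $W'$ satisfies \eqref{eq:wulff}.

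For one direction, use $\phi(t,x)=\psi(x/t)$ at $(1,\xi)$. For the other, let $\phi$ be a test function for $U'$ at $X=(t,x)$. Since $U'$ is constant on the ray through $X$, the restriction of $\phi$ to this ray has a local maximum at $X$. Hence $\partial_t\phi(X)=-(x/t)\cdot\nabla\phi(X)$. Then \eqref{eq:wulff} for $\psi(\xi)=\phi(t,t\xi)$ is the required inequality.
\end{proof}

\section{A non-convex spreading shape}\label{sec:example}

We now prove Proposition~\ref{prop:nonconvex}. The medium contains two disjoint families of tubes, parallel to $e_1$ and to $e_2$. Each tube carries a fast wave of small amplitude, too weak to ignite its neighbours. Accelerating the reaction along channels is an idea of \cite[Section 7]{GR20}. We work with a large period $L$, which a dilation of $x$ reduces to $1$.

\begin{proof}[Proof of Proposition~\ref{prop:nonconvex}]
\emph{Step 1: the equation.} Let $f_0\in C^1(\R)$ be negative on $(0,\alpha)$ and positive on $(\alpha,1)$ for some $\alpha$, with
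$$f_0(u)=-2u\ \text{ on }[0,\tfrac12],\qquad f_0(1)=0>f_0'(1),\qquad\int_0^1f_0>0.$$
Set $\Lambda_0=1+\max_{[0,1]}|f_0'|$ and $c=2\Lambda_0+6$. On $\R^3$ let $\omega=(1-|x|^2)_+$ and $\psi=\omega^3/10$. Then
$$\Delta\psi-c|\nabla\psi|-2\psi=\frac\omega{10}\big(24|x|^2-18\omega-6c|x|\omega-2\omega^2\big).$$
There are $\sigma\in(0,\frac1{10})$ and $M>0$ such that this quantity is nonnegative where $\psi\le\sigma$, and is at least $-M$ everywhere. Let $\zeta\ge0$ be smooth, supported in $(\frac\sigma2,\frac18)$ and equal to $1$ on $[\sigma,\frac1{10}]$.

Consider the lines $\R\times\{mL\}\times\{nL\}$ and $\{mL\}\times\R\times\{(n+\frac12)L\}$, with $m,n\in\Z$. Any two are at distance at least $L/2$. For such a line $\ell$ put $k_\ell(x)=\min(1,e^{2-\dist(x,\ell)})$, so that $\Delta k_\ell\le k_\ell$ weakly. Take $L>8$ so large that $e^{2-L}\le\sigma$ and
$$\sum_{\dist(x,\ell)\ge L/4}k_\ell(x)\le\sigma\qquad\text{for all }x.$$
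Let $\chi\ge0$ be smooth and $L\Z^3$-periodic, equal to $1$ within distance $1$ of the lines and to $0$ beyond distance $2$. Our equation is
$$\partial_tu=\Delta u+f(x,u),\qquad f(x,u)=f_0(u)+s\,u(1-u)+M\chi(x)\zeta(u).$$
By Proposition~\ref{prop:generic}, we can choose $s\in(0,1)$ so that Assumption~\ref{ass} holds with $\bar p=1$.

For the reaction $f_0$, data close to $1$ on a large ball spread with a positive speed \cite{AW}. As $f\ge f_0$ on $[0,1]$, comparison gives \eqref{eq:inv}. It also gives a solution $u$, with datum supported in some ball $B_{R_0}$, that converges locally uniformly to $1$. Theorem~\ref{th:spread}$(ii)$ applies to $u$.

\smallskip
\emph{Step 2: $W(ce_1)\neq0$ and $W(ce_2)\ne0$.} By the choice of $\sigma$ and $M$, the functions $\psi(x-cte_1)$ and $\psi(x-cte_2-\frac L2e_3)$ are subsolutions. Their initial values lie below $u(t_2,\cdot)$ for some $t_2$. So $u(t_2+t,\cdot)\ge\frac1{10}$ at $cte_1$ and at $cte_2+\frac L2e_3$. By the upper bound in \eqref{eq:spread}, the closed set $\{W\ne0\}$ contains $ce_1$ and $ce_2$.

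\smallskip
\emph{Step 3: $W(\xi)=0$ for $\xi=\frac c2(e_1+e_2)$.} We have $f(x,u)\le\Lambda_0(u-\frac18)$ for $u\in[\frac18,1]$. Comparison with planar exponentials gives $u(t,x)\le\frac18+e^{(\Lambda_0+1)t+R_0-|x|}$. Let $T$ be large and $R=(\Lambda_0+2)T$. Then $u\le\frac14$ for $|x|=R$ and $t\le T$. Let $\mathcal B$ be the set of lines meeting $\overline B_{R+L}$, and put
$$h(x)=\frac18\sum_{\ell\in\mathcal B}k_\ell(x)+\frac14e^{R-|x|}\qquad\text{for }|x|\ge R.$$
We have $h\le\frac12$ and $\Delta h\le h$. Suppose that $x$ is within distance $2$ of a line $\ell$. If $\ell\in\mathcal B$, then $h(x)\ge\frac18$. If not, then $|x|\ge R+L-2$ and $h(x)\le\frac\sigma8+\frac\sigma4<\frac\sigma2$. So $\chi\,\zeta(h)\equiv0$ and $f(x,h)\le-h$. Thus $h$ is a supersolution, and $u(T,\cdot)\le h$ for $|x|\ge R$.

Since $c/2=\Lambda_0+3$, the point $x_T=(T-T^{1-\theta})\xi$ is at distance at least $T/2$ from $B_R$ and from each of the $O(T^2)$ lines of $\mathcal B$. Hence $u(T,x_T)\to0$ as $T\to\infty$. Nonzero elements of $\cP$ have a positive minimum, so the lower bound in \eqref{eq:spread} forces $W(\xi)=0$. As $\xi$ is the midpoint of $ce_1$ and $ce_2$, the set $\{W\ne0\}$ is not convex.
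\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{theo}{0}
\section*{Appendix}

We check by a standard transversality argument that Assumption~\ref{ass} is generic.

\begin{prop}\label{prop:generic}
Suppose only that $0$ and $\bar p$ are linearly stable. Then $f(x,u)+s\,u(\bar p(x)-u)$ satisfies Assumption~\ref{ass} for almost every $s$ close to $0$.
\end{prop}

\begin{proof}
The states $0$ and $\bar p$ remain linearly stable for small $s$. Fix $r>N$. The map
$$\mathcal F(q,s)=\dv(A\nabla q)+f(x,q)+s\,q(\bar p-q)$$
is $C^1$ from $W^{2,r}_{\rm per}\times\R$ to $L^r_{\rm per}$. Call a zero $(q,s)$ degenerate if $0<q<\bar p$ and $\lambda_q=0$. At such a zero, the kernel of $\partial_q\mathcal F$ is spanned by a positive function $\varphi$, and its range is $\{h:\int h\varphi=0\}$. The positive function $\partial_s\mathcal F=q(\bar p-q)$ is not in this range. By the implicit function theorem, the nearby zeros form a $C^1$ curve $(q(\tau),s(\tau))$. Countably many such curves cover all degenerate zeros.

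Differentiating $\mathcal F(q(\tau),s(\tau))=0$ and integrating against $\varphi$ shows that $s'(\tau)=0$ at every degenerate point of the curve. By Sard's theorem for $C^1$ functions of one variable, the corresponding values of $s$ form a null set.
\end{proof}

\end{document}
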